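\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Extinction at criticality]{Extinction at criticality for reaction-diffusion equations with branching noise}
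\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the KPP equation with branching noise dies out at its critical parameter. This decides the case left open by the phase transition theorem of Mueller and Tribe. More generally, the survival probability depends continuously on the reaction term, within a class that includes bistable reactions. The couplings needed in the proof are obtained from invariant cones. For the KPP equation we also show that the transition is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Consider the stochastic reaction-diffusion equation
\begin{align}\label{SPDE}
\left\{
\begin{array}{rcl}
\partial_t u & = & \partial_{xx} u + u\,g(u) + \sqrt{u}\,\dot W \medskip
\\ u_0 & = & \psi
\end{array}
\right.
\end{align}
on the real line. Here $\dot W$ is a space-time white noise, and $\psi \geq 0$ is continuous with compact support. The solution is the density of a population with per capita growth rate $g$. Its \emph{survival probability} is
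\begin{align*}
\rho(g,\psi) := \bbp( u_t \neq 0 \text{ for all } t \geq 0 ).
\end{align*}

The basic example is the logistic rate $g(u) = \theta - u$. Then (\ref{SPDE}) is the KPP equation with branching noise. It is the scaling limit of long range contact processes \cite{MT95}, and in physics it is the Langevin equation of directed percolation. Mueller and Tribe \cite[Thm. 1]{MT94} found a constant $\theta_c \in (0,\infty)$ such that, for all $\psi \neq 0$,
\begin{align}\label{MT}
\rho = 0 \quad \text{if $\theta < \theta_c$,} \qquad \rho > 0 \quad \text{if $\theta > \theta_c$.}
\end{align}
For $\theta > \theta_c$, stationary laws were studied in \cite{HT}, travelling waves in \cite{Tribe,Kliem1}, and front speeds in \cite{Kliem2}. Statement (\ref{MT}) leaves out $\theta = \theta_c$, and so it does not say whether $\rho$ jumps there. As far as we know, this has remained undecided. The corresponding question for a related system is raised in \cite[Sec. 1.1]{MT11}. For growth rates with an Allee effect, such as $g(u) = \theta + bu - u^2$ with $b>0$, the equation without noise has a discontinuous transition. The effect of noise on this discontinuity has been discussed on the basis of heuristics and simulations \cite{Hinrichsen,Villa}.

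Our aim is to decide the critical case for all these equations at once. We show that $\rho(g,\psi)$ is continuous in $g$ under locally uniform convergence, at every $g$ in a class containing all nonconstant polynomials with negative leading coefficient (Theorem \ref{thm-main}). For each such $g$, the family $\theta + g$ has a finite critical value, and at this value the solution dies out almost surely (Theorem \ref{thm-critical}). In the logistic case it follows that the upper stationary law tends to $\delta_0$ as $\theta \downarrow \theta_c$. In that case we also prove exponential decay for every $\theta < \theta_c$, and a linear lower bound for $\rho$ above $\theta_c$ (Theorem \ref{thm-KPP}).

The closest earlier results concern particle systems. Extinction at criticality is due to Bezuidenhout and Grimmett \cite{BG} for the contact process, and to Bezuidenhout and Gray \cite{BGray} for attractive spin systems. We follow their plan, as presented in \cite[Sec. I.2]{Liggett}, of characterizing survival by a condition in finite volume. Their arguments rest on a graphical construction and on counting particles. Neither is available for (\ref{SPDE}). Pathwise uniqueness fails already for $g=0$ \cite{LiSun}, and arbitrarily small amounts of mass can cross a boundary.

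We replace the graphical construction by the method of Tappe \cite{Tappe}, who builds on Milian \cite{Milian}. He proves invariance of a cone by passing to the Yosida approximation, which points inward, and projecting onto finitely many step functions. As a result, the only condition on the semigroup is that it preserves the cone. We apply this to pairs of regularized equations on \emph{different} intervals, so that the singular flux through the inner boundary is absorbed in the semigroup. One cone then yields monotone couplings, positive correlations, and a bound for the extinction probability in terms of the mass leaving a box. The counting of particles is replaced by a lower bound that is linear in the mass (Lemma \ref{lemma-linear}). Theorem \ref{thm-main} uses neither duality nor subadditivity.

Section \ref{sec-sol} fixes the notion of solution. Section \ref{sec-cones} derives the couplings from invariant cones. In Section \ref{sec-seeds} we show that large mass creates regions of high density, and in Section \ref{sec-FV} we treat the finite-volume condition. The main theorems follow in Section \ref{sec-main}, and Section \ref{sec-app} applies them to the logistic and the bistable equation. Appendix \ref{app} contains the moment estimates.

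\section{Solutions and changes of measure}\label{sec-sol}

This section collects the basic properties of (\ref{SPDE}) on the line and on intervals. Throughout, $f(u) := u g(u)$.

\begin{definition}
A locally Lipschitz function $g : \R_+ \to \R$ is \emph{admissible} if there are $\kappa, r \geq 1$ with
\begin{align*}
|g(u)| \leq \kappa (1 + u^r) \quad \text{and} \quad f(v) - f(u) \leq \kappa (v-u) \quad \text{for all $0 \leq u \leq v$.}
\end{align*}
It is \emph{confining} if moreover, for some $\gamma > 0$ and possibly after enlarging $\kappa$,
\begin{align}\label{confining}
f(u) \leq \kappa u - u^{1+\gamma}/\kappa \quad \text{for all $u \geq 0$.}
\end{align}
\end{definition}

Constants are admissible, and nonconstant polynomials with negative leading coefficient are confining.

By a \emph{domain} $D$ we mean $\R$ or a bounded open interval with integer endpoints. Functions on $D$ are extended by zero. Let $\calc_D$ be the set of nonnegative continuous functions on $\R$ that have compact support and vanish outside $D$. Let $\Delta_D$ be the Dirichlet Laplacian, with semigroup $S_t^D$ and kernel $p_t^D$. We equip $\cale := C_0(\R) \cap L^1(\R)$ with the sum of the two norms and put $\Omega := C(\R_+;\cale)$. Finally, $\la a,b \ra := \int ab \, dx$.

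\begin{definition}
A \emph{solution on $D$} starting from $\psi \in \calc_D$ is a nonnegative adapted process $u$ with paths in $\Omega$ and $u_0 = \psi$, vanishing outside $D$, with the following property. For every $\chi \in C_b^2(\overline D)$ vanishing on $\partial D$,
\begin{align}\label{MP}
M_t(\chi) := \la u_t,\chi \ra - \la \psi,\chi \ra - \int_0^t \big( \la u_s,\chi'' \ra + \la f(u_s),\chi \ra \big) ds
\end{align}
is a continuous local martingale with quadratic variation $\int_0^t \la u_s,\chi^2 \ra ds$.
\end{definition}

As usual, $M$ extends to an orthogonal martingale measure and $u$ satisfies the mild equation \cite{Walsh,Perkins}. For $g=0$ a solution is the density of super-Brownian motion killed at $\partial D$. That process is unique in law and Markov, and its support stays bounded on bounded time intervals; see \cite[Chaps. II, III]{Perkins} and \cite[Sec. 3.1]{MT11}. The next result is a form of Dawson's Girsanov theorem.

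\begin{proposition}\label{prop-wp}
For admissible $g$ and $\psi \in \calc_D$ there is a solution on $D$, and its law $\bbp_\psi^{D,g}$ is unique. These laws form a Markov family on $\calc_D$, and the support stays bounded on bounded time intervals. For another admissible $\tilde g$ we have, on $\calf_t$,
\begin{align}\label{Girsanov}
\frac{d\bbp_\psi^{D,\tilde g}}{d\bbp_\psi^{D,g}} = \exp \bigg( \int_0^t \!\! \int (\tilde g - g)(u_s) \, dM - \frac12 \int_0^t \la u_s, (\tilde g - g)(u_s)^2 \ra ds \bigg).
\end{align}
\end{proposition}

\begin{proof}
Existence is part of Lemma \ref{lemma-app}. Let $\tau_N$ be the first time at which $\| u_t \|_\cale \geq N$. Up to time $t \wedge \tau_N$ the integral $\int \la u_s,g(u_s)^2 \ra ds$ is bounded. Hence Girsanov's theorem turns any solution into a solution of the stopped problem with $g=0$, whose law is unique. So on $\{ \tau_N > t \}$ the law of any solution has the stated exponential density with respect to $\bbp_\psi^{D,0}$. Since $\tau_N \to \infty$ on all of $\Omega$, uniqueness and (\ref{Girsanov}) follow. The density is a multiplicative functional, so the remaining assertions carry over from $g=0$.
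\end{proof}

\begin{corollary}\label{cor-TV}
If $g_k,g$ are admissible and $g_k \to g$ locally uniformly, then $\bbp_\psi^{D,g_k} \to \bbp_\psi^{D,g}$ in total variation on each $\calf_t$.
\end{corollary}

\begin{proof}
The densities (\ref{Girsanov}) have mean one and tend to one in probability.
\end{proof}

We omit $g$ from the notation when it is fixed, and $D$ when $D = \R$. We write $q(\psi) := 1 - \rho(g,\psi)$ for the extinction probability on $\R$, and $X_t := \la u_t,1 \ra$ for the total mass. The \emph{exit mass} $Y$ is the continuous process defined by
\begin{align}\label{def-Y}
X_t = X_0 + \int_0^t \la f(u_s),1 \ra ds + M_t(1) - Y_t.
\end{align}
For $D = \R$ we have $Y=0$.

\begin{lemma}\label{lemma-exit}
Let $D$ be bounded. Then $Y$ is nondecreasing, and $Y_t = 0$ if $u$ vanishes on a neighborhood of $\partial D$ during $[0,t]$. For $\eta \in C^2(\overline D)$ with $\eta = 1$ on $\partial D$,
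\begin{align}\label{Y-eta}
Y_t + \la u_t,\eta \ra = \la \psi,\eta \ra + \int_0^t \big( \la u_s,\eta'' \ra + \la f(u_s),\eta \ra \big) ds + M_t(\eta).
\end{align}
\end{lemma}

\begin{proof}
Choose concave test functions $0 \leq \chi_i \leq 1$ that equal one at distance at least $1/i$ from $\partial D$. Comparing (\ref{MP}) with (\ref{def-Y}) gives $Y_t = \lim_i \int_0^t \la u_s,-\chi_i'' \ra ds$ in probability. This proves the first two claims. For the last one, subtract (\ref{MP}) with $\chi = 1-\eta$ from (\ref{def-Y}).
\end{proof}

\begin{lemma}\label{lemma-die}
On every domain,
\begin{align*}
\bbp_\psi^D(u_t = 0) \geq \exp \bigg( - \frac{2\kappa \la \psi,1 \ra}{1 - e^{-\kappa t}} \bigg), \quad t > 0.
\end{align*}
In particular, $0$ is absorbing and $q(\psi) \geq e^{-2\kappa \la \psi,1 \ra}$.
\end{lemma}

\begin{proof}
Let $\lambda > 0$ solve $\lambda' = \kappa \lambda - \lambda^2/2$. Since $f(u) \leq \kappa u$ and $Y$ is nondecreasing, It\^o's formula shows that $\exp(-\lambda(t-s) X_s)$, $s \leq t$, is a submartingale. As $\lambda(0) \to \infty$ we have $\lambda(t) \to 2\kappa/(1-e^{-\kappa t})$.
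\end{proof}

\section{Invariant cones and couplings}\label{sec-cones}

We now derive the order properties of (\ref{SPDE}) for admissible $g$. The tool is the following case of \cite[Thm. 6.8 and Prop. 10.5]{Tappe}.

\begin{theorem}[Tappe]\label{thm-Tappe}
Let $\Lambda$ be an isomorphism from a Hilbert space $\calh$ onto a separable $L^2$-space, and put $\calk := \{ h \in \calh : \Lambda h \geq 0 \}$. Assume that:
\begin{enumerate}
\item $A$ generates a $C_0$-semigroup of contractions on $\calh$ that maps $\calk$ into itself.
\item The maps $\alpha,\sigma^1,\ldots,\sigma^d : \calh \to \calh$ are Lipschitz.
\item For $h \in \calk$ we have $\Lambda \alpha(h) \geq 0$ and $\Lambda \sigma^j(h) = 0$ almost everywhere on $\{ \Lambda h = 0 \}$.
\end{enumerate}
Let $\beta^1,\ldots,\beta^d$ be independent Brownian motions. Then every mild solution of $dh = (Ah + \alpha(h))dt + \sum_j \sigma^j(h) d\beta^j$ that starts in $\calk$ stays in $\calk$.
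\end{theorem}

To apply this result we regularize. For $n \in \N$ and $j \in \Z$ set
\begin{align*}
f_n(u) := u^+ g(u^+ \wedge n), \quad \sigma_n(u) := \sqrt{u^+ + \tfrac1n} - \sqrt{\tfrac1n}, \quad e_j := 2^{n/2} \one_{[j2^{-n},(j+1)2^{-n})}.
\end{align*}
The functions $f_n$ and $\sigma_n$ are Lipschitz and vanish at zero, and $\sigma_n(u)^2 \leq u^+$. Given independent Brownian motions $(\beta^j)_{j \in \Z}$, consider in $L^2(D)$ the equation
\begin{align}\label{approx}
du^n = \big( \Delta_D u^n + f_n(u^n) \big) dt + \sum_j \sigma_n(u^n) e_j \, d\beta^j, \quad u_0^n = \psi.
\end{align}
The sum runs over the dyadic cells in $\overline D$ if $D$ is bounded, and over those in $[-n,n]$ if $D = \R$. Whenever a bounded domain is compared with $\R$, we take $n$ so large that it lies in $[-n,n]$. Equation (\ref{approx}) has a unique mild solution, which is a function of the Brownian motions in the sum. By Lemma \ref{lemma-app} and Proposition \ref{prop-wp}, its law converges weakly on $\Omega$ to $\bbp_\psi^{D,g}$.

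\begin{lemma}\label{lemma-comp}
Let $D \subset \tilde D$, $g \leq \tilde g$ and $\psi \leq \tilde\psi$, and let $b^j : \R_+ \to \R_+$ be step functions. Let $\tilde u^n$ solve (\ref{approx}) with data $(\tilde D,\tilde g,\tilde\psi)$ and with $\beta^j$ replaced by $\beta^j + \int_0^\cdot b^j ds$. Then $0 \leq u^n \leq \tilde u^n$ almost surely.
\end{lemma}

\begin{proof}
By the Markov property we may assume that the $b^j$ are constant. Take
\begin{align}\label{cone}
\calh = L^2(D) \times L^2(\tilde D), \quad \Lambda h = (h_1,h_2-h_1), \quad \calk = \{ 0 \leq h_1 \leq h_2 \}.
\end{align}
The semigroup $(S_t^D,S_t^{\tilde D})$ preserves $\calk$, because $0 \leq p_t^D \leq p_t^{\tilde D}$. On $\{ h_1 = 0 \}$ the coefficients of the first component vanish. On $\{ h_1 = h_2 \}$ the noise coefficients of the two components agree, and their drifts differ by $\tilde f_n(h_1) - f_n(h_1) + \sum_j \sigma_n(h_1) e_j b^j \geq 0$. So Theorem \ref{thm-Tappe} applies.
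\end{proof}

For the logistic equation, couplings like the next one appear in \cite[Sec. 2]{MT94}.

\begin{proposition}\label{prop-mono}
Let $D_1,\ldots,D_k \subset D$ be disjoint domains, let $g \leq \tilde g$, and let $\psi_i \in \calc_{D_i}$ and $\psi \in \calc_D$ satisfy $\psi_i \leq \psi$. There is a coupling of independent processes $u^{(i)}$ with laws $\bbp_{\psi_i}^{D_i,g}$ and a process $u$ with law $\bbp_\psi^{D,\tilde g}$ such that $u^{(i)} \leq u$ for all $i$. In particular, $\rho$ is nondecreasing in both arguments.
\end{proposition}

\begin{proof}
For (\ref{approx}) the order is given by Lemma \ref{lemma-comp}, and disjoint domains use different Brownian motions. Order and independence pass to any joint weak limit point.
\end{proof}

A set $O \subset \Omega$ is \emph{increasing} if it is stable under adding nonnegative paths. For heat equations with Lipschitz coefficients, positive correlations were obtained in \cite{CKNP}.

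\begin{proposition}\label{prop-FKG}
Any two open increasing subsets of $\Omega$ are positively correlated under $\bbp_\psi^D$, and hence so are their complements.
\end{proposition}

\begin{proof}
Let $F_1,F_2$ be bounded, continuous and increasing on $\Omega$. Let $\xi$ be the vector of increments of the Brownian motions in (\ref{approx}) along a finite time grid, and write $\E[F_i(u^n) \,|\, \xi] = \Gamma_i(\xi)$. Adding a vector $b \geq 0$ to $\xi$, with the Brownian bridges kept fixed, is a shift as in Lemma \ref{lemma-comp}. Hence $\Gamma_i(\cdot + b) \geq \Gamma_i$ almost everywhere. The mollifications of $\Gamma_i$ are therefore nondecreasing, and Harris' inequality for product measures gives ${\rm Cov}(\Gamma_1(\xi),\Gamma_2(\xi)) \geq 0$.

Refining and extending the grid yields ${\rm Cov}(F_1(u^n),F_2(u^n)) \geq 0$ by martingale convergence, and we let $n \to \infty$. Finally, fix a translation invariant metric on $\Omega$. If $O$ is open and increasing, then the functions $1 \wedge k \, {\rm dist}(\cdot,O^c)$ are continuous and increasing, and they converge to $\one_O$.
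\end{proof}

The third coupling describes what becomes of the mass that leaves an interval.

\begin{proposition}\label{prop-branch}
Let $D$ be bounded and $\psi \in \calc_D$. There is a coupling of a solution $u$ on $D$ and a solution $v$ on $\R$, both starting from $\psi$, such that $u \leq v$ and
\begin{align}\label{branch}
\E \big[ e^{-2\kappa \la v_t - u_t,1 \ra} \,\big|\, u \big] \geq e^{-2\kappa Y_t}, \quad t \geq 0.
\end{align}
Here $Y$ is the exit mass of $u$, and we condition on the whole path of $u$.
\end{proposition}

\begin{proof}
Let $u^n$ solve (\ref{approx}) on $D$. With an independent copy $(\tilde\beta^j)$ of $(\beta^j)$, let $v^n$ start from $\psi$ and solve
\begin{align}\label{approx-v}
dv^n = \big( \Delta_\R v^n + f_n(v^n) \big) dt + \sum_j \sigma_n(u^n) e_j \, d\beta^j + \sum_j \sigma_n(v^n - u^n) e_j \, d\tilde\beta^j,
\end{align}
where we sum over the cells in $[-n,n]$. Use the cone (\ref{cone}) with $\tilde D = \R$. In the difference of the two components the $\beta$-terms cancel, and the other coefficients vanish on $\{ h_1 = h_2 \}$. So Theorem \ref{thm-Tappe} gives $0 \leq u^n \leq v^n$. By Lemma \ref{lemma-app}, a subsequence of $(u^n,v^n)$ converges in law to a pair of solutions $u \leq v$. Denote their martingale measures by $M^u$ and $M^v$, and put $V_t := \la v_t - u_t,1 \ra$.

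The martingale part of $\la v^n,1 \ra$ is $B^n + N^n$, where $B^n$ and $N^n$ come from the first and the second sum in (\ref{approx-v}). Take $\chi_i$ from the proof of Lemma \ref{lemma-exit}. The squared $L^2$-distance between $B_t^n$ and the martingale part of $\la u_t^n,\chi_i \ra$ is at most $\E \int_0^t \la u_s^n,(1-\chi_i)^2 \ra ds$. This tends to zero as $i \to \infty$, uniformly in $n$. Hence, jointly with $(u^n,v^n)$, the finite-dimensional distributions of $N^n$ converge to those of $N := M^v(1) - M^u(1)$.

The process $N^n$ is a martingale even when the whole path of $(\beta^j)$, and thus of $u^n$, is added to the initial $\sigma$-field. Its bracket converges to $\int_0^t V_s ds$, as in the proof of Lemma \ref{lemma-app}, and its moments are bounded in $n$. So $N$ is a continuous martingale with bracket $\int_0^t V_s ds$ in the filtration $\sigma(u) \vee \sigma(v_s : s \leq t)$. By (\ref{def-Y}),
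\begin{align*}
V_t - Y_t = \int_0^t \la f(v_s) - f(u_s),1 \ra ds + N_t,
\end{align*}
and the integrand is at most $\kappa V_s$. By It\^o's formula, $e^{-2\kappa(V-Y)}$ is a local submartingale starting at one. On $[0,t]$ it is bounded by $e^{2\kappa Y_t}$, which is $\sigma(u)$-measurable. This proves (\ref{branch}).
\end{proof}

\begin{corollary}\label{cor-branch}
\begin{enumerate}
\item For bounded $D$, $\psi \in \calc_D$ and $b,t \geq 0$ we have
\begin{align*}
\bbp_\psi^D(X_t + Y_t \leq b) \leq e^{2\kappa b} q(\psi).
\end{align*}
\item For $\psi \in \calc_\R$ and $t \geq 0$, the law of $u_t$ under $\bbp_\psi^{(-L,L)}$ converges in total variation to its law under $\bbp_\psi$ as $L \to \infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lemma-die} and (\ref{branch}),
\begin{align*}
q(\psi) = \E\, q(v_t) \geq \E\, e^{-2\kappa \la v_t,1 \ra} \geq \E\, e^{-2\kappa(X_t + Y_t)},
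\end{align*}
which gives (1). With probability tending to one as $L \to \infty$, the process $v$, and hence $u$, vanishes near $\pm L$ during $[0,t]$. Then $Y_t = 0$, and (\ref{branch}) forces $u_t = v_t$.
\end{proof}

\section{The creation of seeds}\label{sec-seeds}

The purpose of this section is to show that a large mass at the boundary of a space-time box produces a region of high density near that boundary. We fix a confining $g$.

\begin{lemma}\label{lemma-linear}
Let $D$ be a bounded domain, $I \subset D$ a nondegenerate compact interval, and $K > 0$. There is $c > 0$ such that
\begin{align*}
\bbp_\psi^D( u_1 > K \text{ on } I ) \geq c \int_I (\psi \wedge 1) \, dx \quad \text{for all $\psi \in \calc_D$.}
\end{align*}
\end{lemma}

\begin{proof}
Fix a compact interval $I' \subset D$ containing $I$ in its interior. By Proposition \ref{prop-mono} we may assume that $\psi \leq 1$ and that $\psi$ is supported in $I'$. Put $m := \la \psi,1 \ra$. No constant below depends on $\psi$.

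\emph{Step 1.} By (\ref{moments}) we have $\E|f(u_s)| + \E u_s^2 \leq C S_s^D \psi$ for $s \leq 1$. The mild equation gives $\E u_t \geq (1 - Ct) S_t^D \psi$. Fix $t \in (0,\frac12]$ with $Ct \leq \frac12$. Since $u \wedge b \geq u - u^2/b$, we get $\E[u_t \wedge b] \geq \frac14 S_t^D \psi$ for a large constant $b \geq 1$. The kernel $p_t^D$ is bounded below on $I \times I'$. Hence $\xi := \int_I (u_t \wedge 1) dx$ satisfies $\E \xi \geq c_1 m$ with $c_1 > 0$. Lemma \ref{lemma-die} gives $\bbp(\xi > 0) \leq C_1 m$. With $a := c_1/(2C_1)$ it follows that
\begin{align*}
|I| \, \bbp(\xi \geq a) \geq c_1 m - a C_1 m = c_1 m/2.
\end{align*}

\emph{Step 2.} Put $s := 1-t$ and $O := \{ u_s > K \text{ on } I \}$. By the Markov property and monotonicity, it remains to bound $\bbp_\psi^{D,g}(O)$ from below, uniformly over $\psi \in \calc_D$ with $\psi \leq 1$ and $\int_I \psi \geq a$.

Let $\mathbb{Q}$ be the law of the solution with constant growth rate $\lambda > 0$. Under $\mathbb{Q}$, the process $w_\tau := e^{-\lambda \tau} u_\tau$ solves the heat equation driven by a martingale measure with intensity $e^{-\lambda \tau} w_\tau \leq w_\tau$. The induction proving (\ref{moments}) therefore bounds the moments of $w$ uniformly in $\lambda$. By the Burkholder--Davis--Gundy inequality and (\ref{kernel}), the field $Z := w_s - S_s^D \psi$ satisfies
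\begin{align*}
\E_{\mathbb{Q}} |Z(x) - Z(y)|^8 \leq C \big( |x-y| \wedge \eps_\lambda \big)^4 \leq C \eps_\lambda^2 |x-y|^2, \quad \eps_\lambda := \int_0^s \frac{e^{-\lambda \tau}}{\sqrt{s-\tau}} d\tau.
\end{align*}
Moreover $Z = 0$ on $\partial D$. By Kolmogorov's criterion, $\| Z \|_\infty \to 0$ in probability as $\lambda \to \infty$, uniformly in $\psi$. Since $S_s^D \psi$ is bounded below on $I$, we can fix $\lambda$ such that $\mathbb{Q}(O) \geq \frac12$ for all $\psi$ in question.

By (\ref{Girsanov}) and (\ref{moments}), the relative entropy of $\mathbb{Q}$ with respect to $\bbp_\psi^{D,g}$ on $\calf_s$ is
\begin{align*}
\frac12 \E_{\mathbb{Q}} \int_0^s \la u_\tau,(\lambda - g(u_\tau))^2 \ra d\tau \leq C_2.
\end{align*}
The entropy inequality gives $\mathbb{Q}(O) \log (1/\bbp_\psi^{D,g}(O)) \leq C_2 + \log 2$, which is the required bound.
\end{proof}

Next we construct test functions. Fix an integer $\nu \geq 3$ with $1 - 2/\nu \geq 1/(1+\gamma)$, and set $s_0 := 1/(2\sqrt\kappa)$. Choose $\zeta \in C^2(\R_+)$, positive on $[0,1)$, with
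\begin{align*}
\zeta(s) = \cos(\sqrt\kappa \, s) \quad \text{for $s \leq s_0$,} \qquad \zeta(s) = ((1-s)^+)^\nu \quad \text{for $s \geq \tfrac34$.}
\end{align*}
For $T \geq 1$ and $t \in [0,T]$ put $h(t) := ((t-T+1)^+)^\nu$.

\begin{lemma}\label{lemma-test}
There is a constant $C_0$, independent of $T$, such that for all $u,s \geq 0$ and $t \in [0,T]$,
\begin{align*}
u \zeta''(s) + f(u) \zeta(s) &\leq C_0 (u \wedge 1) \one_{[s_0,1]}(s),
\\ u h'(t) + f(u) h(t) &\leq C_0 (u \wedge 1) \one_{[T-1,T]}(t).
\end{align*}
Consequently, on every domain,
\begin{align}\label{mass-bound}
\E_\psi^D X_T \leq C_0 \int_{T-1}^T \E_\psi^D \la u_t \wedge 1,1 \ra dt.
\end{align}
\end{lemma}

\begin{proof}
For $s \leq s_0$ we have $\zeta'' + \kappa \zeta = 0$. On $[s_0,1]$ we have $|\zeta''| + \kappa \zeta \leq C \zeta^{1/(1+\gamma)}$ by the choice of $\nu$. With $y := u \zeta^{1/(1+\gamma)}$, condition (\ref{confining}) bounds the left-hand side by $Cy - y^{1+\gamma}/\kappa$. This is bounded above, and it is at most a constant times $u$. The same argument applies to $h$. For (\ref{mass-bound}), apply the product rule to $h(t) X_t$, drop the term $-h \, dY$, localize, and use Fatou's lemma.
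\end{proof}

\begin{definition}
Fix $K > 0$ and $R \in \N$. A path has a \emph{seed} at $(t,x) \in \R_+ \times \Z$ if $u_t > K$ on $[x-R,x+R]$.
\end{definition}

For $\ell \in \N$ put $L := \ell + R + 1$ and $D_\ell := (-L,L)$. We consider seeds at the sides and at the top of a box:
\begin{align*}
G_T^\pm &:= \{ \text{there is a seed at $(t,\pm\ell)$ with $t \in [0,T]$} \},
\\ H_T^\pm &:= \{ \text{there is a seed at $(t,\pm x)$ with $t \in [T,T+1]$ and $0 \leq x \leq \ell$} \}.
\end{align*}
Let $G_T := G_T^+ \cup G_T^-$ and $H_T := H_T^+ \cup H_T^-$. All these events are open and increasing. We also allow $\ell = \infty$, with $D_\infty := \R$ and $G_T := \emptyset$.

\begin{proposition}\label{prop-seed}
For each $\eps > 0$ there is $b = b(\eps,g,K,R)$ such that
\begin{align*}
\bbp_\psi^{D_\ell} \big( \{ X_T + Y_T > b \} \cap G_{T+1}^c \cap H_T^c \big) \leq \eps
\end{align*}
for all $T \geq 1$, all $\ell \in \N \cup \{ \infty \}$ and all $\psi \in \calc_\R$ supported in $[-L+1,L-1]$.
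\end{proposition}

\begin{proof}
Let $J^\pm := \pm[L-1,L-s_0]$ and $\eta(x) := \zeta(L-|x|)$. For $\ell = \infty$ let $J^\pm := \emptyset$ and $\eta := 0$. Put $m_t^\pm := \int_{J^\pm} (u_t \wedge 1) dx$ and, for $t \leq T$,
\begin{align*}
Z_t &:= Y_t + \la u_t,\eta \ra + h(t) X_t,
\\ A_t &:= \int_0^t \big( m_s^+ + m_s^- + \one_{[T-1,T]}(s) \la u_s \wedge 1,1 \ra \big) ds.
\end{align*}
Then $Z \geq 0$, $Z_0 = 0$ and $Z_T \geq X_T + Y_T$. By (\ref{def-Y}), (\ref{Y-eta}) and Lemma \ref{lemma-test}, $Z$ is at most $C_0 A$ plus a local martingale starting at zero. Stopping when $A$ exceeds $a$, we get
\begin{align}\label{Lenglart}
\bbp( X_T + Y_T > b, \ A_T \leq a ) \leq C_0 a/b.
\end{align}
We claim that
\begin{align}\label{A-bound}
\E \big[ A_T ; G_{T+1}^c \cap H_T^c \big] \leq C,
\end{align}
where $C$ depends only on $g,K,R$. Given this, the probability in question is at most $C/a + C_0 a/b$, and we choose first $a$ and then $b$.

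For the sides, apply Lemma \ref{lemma-linear} on $(L-2R-2,L)$ with $I = [L-2R-1,L-s_0]$. This interval contains both $J^+$ and $[\ell-R,\ell+R]$, and by translation invariance the constant does not depend on $\ell$. By Proposition \ref{prop-mono}, given $\calf_t$ there is a seed at $(t+1,\ell)$ with probability at least $c m_t^+$. Therefore
\begin{align*}
c \int_0^T \E \big[ m_t^+ ; (G_t^+)^c \big] dt \leq \int_0^T \big( \bbp(G_{t+1}^+) - \bbp(G_t^+) \big) dt \leq 1.
\end{align*}
The same holds on the left side.

For the top, fix $t \in [T-1,T]$. For integers $|x| \leq \ell$ put $y_x := \int_{x-1/2}^{x+1/2} (u_t \wedge 1)$, and let $y := \sum_x y_x$. Then $\la u_t \wedge 1,1 \ra \leq y + 2R + 2$. Some residue class modulo $2R+2$ contributes at least $y/(2R+2)$ to the sum. For $x$ in this class, the domains $(x-R-1,x+R+1) \subset D_\ell$ are disjoint. Proposition \ref{prop-mono} and Lemma \ref{lemma-linear} thus give $\bbp(H_T^c \,|\, \calf_t) \leq e^{-c'y}$, with $c' > 0$ depending only on $g,K,R$. Hence
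\begin{align*}
\E \big[ \la u_t \wedge 1,1 \ra ; H_T^c \big] \leq 2R + 2 + \sup_{y \geq 0} y e^{-c'y}.
\end{align*}
This proves (\ref{A-bound}).
\end{proof}

\begin{corollary}\label{cor-seed}
\begin{enumerate}
\item On a bounded domain, every solution dies out almost surely.
\item On $\R$, almost every surviving path has a seed.
\end{enumerate}
\end{corollary}

\begin{proof}
If $D$ is bounded, then $\E_\psi^D X_1 \leq C_0 |D|$ by (\ref{mass-bound}). So Lemma \ref{lemma-die} bounds $\bbp_\psi^D(u_2 = 0)$ from below, uniformly in $\psi$. On $\R$, Proposition \ref{prop-seed} gives $b$ such that $\bbp_\psi(X_1 \leq b) + \bbp_\psi(H_1) \geq \frac12$ for all $\psi$. So $\bbp_\psi(\{ u_2 = 0 \} \cup H_1)$ is bounded below uniformly as well. In both cases we iterate with the Markov property.
\end{proof}

\section{A finite-volume condition for survival}\label{sec-FV}

We now relate survival to four events in a bounded box. Let $\varphi \in \calc_\R$ be even. Choose $K > 0$ and $R \in \N$ with $\varphi \leq K \one_{[-R,R]}$, and define seeds with these parameters. A seed at $(t,x)$ then implies $u_t \geq \varphi(\cdot - x)$.

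\begin{definition}
The pair $(g,\varphi)$ satisfies \emph{condition ${\rm FV}(\delta)$} if there are integers $\ell > R$ and $T \geq 2$ such that each of the events $G_{T+2}^+$, $G_{T+2}^-$, $H_T^+$, $H_T^-$ has probability greater than $1-\delta$ under $\bbp_\varphi^{D_\ell,g}$.
\end{definition}

\begin{lemma}\label{lemma-either}
Let $g$ be confining and $q(\varphi) < \eps$. There are integers $T_0 \geq 2$ and $\ell_0 > R$ such that
\begin{align*}
\bbp_\varphi^{D_\ell} \big( G_{T+1}^c \cap H_T^c \big) \leq 2\eps \quad \text{for all integers $T \geq T_0$ and $\ell \geq \ell_0$.}
\end{align*}
\end{lemma}

\begin{proof}
Take $b$ from Proposition \ref{prop-seed}. Under $\bbp_\varphi$, the martingale $q(u_t)$, $t \in \N$, converges to the indicator of extinction. Hence there is $T_0 \geq 2$ with
\begin{align*}
\E_\varphi \big[ 1 \wedge e^{2\kappa b} q(u_{T_0}) \big] < \eps.
\end{align*}
By Corollary \ref{cor-branch}(2), the same holds under $\bbp_\varphi^{D_\ell}$ for all large $\ell$. Since $Y$ is nondecreasing, the Markov property at $T_0$ and Corollary \ref{cor-branch}(1) give $\bbp_\varphi^{D_\ell}(X_T + Y_T \leq b) < \eps$ for all $T \geq T_0$. Now add the bound of Proposition \ref{prop-seed}.
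\end{proof}

\begin{proposition}\label{prop-nec}
Let $g$ be confining and $\delta \in (0,1)$. If $q(\varphi) < \delta^4/2$, then $(g,\varphi)$ satisfies ${\rm FV}(\delta)$.
\end{proposition}

\begin{proof}
Choose $\eps$ with $q(\varphi) < \eps < \delta^4/2$, and put $a := \sqrt{2\eps} < \delta^2$. Take $T_0$ and $\ell_0$ from Lemma \ref{lemma-either}. The solution on $D_\ell$ is dominated by the one on $\R$, whose support is bounded up to time $T_0+1$. So we can fix $\ell \geq \ell_0$ such that $\bbp(G_{T_0+1}^c) > a$, where $\bbp := \bbp_\varphi^{D_\ell}$. By Proposition \ref{prop-FKG},
\begin{align}\label{product}
\bbp(G_{T+1}^c) \, \bbp(H_T^c) \leq a^2 \quad \text{for all integers $T \geq T_0$.}
\end{align}
Corollary \ref{cor-seed}(1) gives $\bbp(H_T^c) \to 1$, so $\bbp(G_{T+1}^c) \leq a$ for large $T$. Hence there is an integer $T \geq T_0$ with
\begin{align*}
\bbp(G_{T+1}^c) > a \geq \bbp(G_{T+2}^c).
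\end{align*}
For this $T$, (\ref{product}) gives $\bbp(H_T^c) \leq a$. Reflection symmetry and Proposition \ref{prop-FKG} yield
\begin{align*}
\bbp \big( (G_{T+2}^\pm)^c \big)^2 \leq \bbp(G_{T+2}^c) < \delta^2 \quad \text{and} \quad \bbp \big( (H_T^\pm)^c \big)^2 \leq \bbp(H_T^c) < \delta^2,
\end{align*}
as required.
\end{proof}

For the converse we use a standard fact about oriented percolation \cite[Thm. 4.1]{Durrett}. Its sites are the pairs $(j,k) \in \Z \times \N_0$ with $j+k$ even, and its edges lead from $(j,k)$ to $(j \pm 1,k+1)$.

\begin{lemma}\label{lemma-OP}
For each $\eps > 0$ there is $a > 0$ with the following property. Suppose that sites are declared bad at random, in such a way that, for every $N$, any $N$ sites at mutual $\ell^\infty$-distance greater than $6$ are all bad with probability at most $a^N$. Then with probability at least $1-\eps$ there is an infinite path from $(0,0)$ without bad sites.
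\end{lemma}

\begin{proposition}\label{prop-suff}
For each $\eps > 0$ there is $\delta \in (0,1)$, depending only on $\eps$, such that $\rho(g,\varphi) \geq 1-\eps$ whenever $g$ is admissible and $(g,\varphi)$ satisfies ${\rm FV}(\delta)$.
\end{proposition}

\begin{proof}
Take $a$ from Lemma \ref{lemma-OP} and choose $\delta$ with $\sqrt{80\delta} \leq a \wedge 1$. We run the steering construction of \cite{BG} for equation (\ref{approx}), whose solutions are functions of the noise.

\emph{Step 1: Moves.} By continuity of the paths, the four probabilities in ${\rm FV}(\delta)$ still exceed $1-\delta$ if we count only seeds whose times lie in a fine dyadic grid. The restricted events are open. So the same bounds hold for (\ref{approx}) for all large $n$. Fix such an $n$, and let $(\calf_t)$ be the filtration of $(\beta^j)_{j \in \Z}$.

For a grid time $s$ and $x \in \Z$, let $u^{s,x}$ solve (\ref{approx}) on $x + D_\ell$, starting at time $s$ from $\varphi(\cdot - x)$. A \emph{move} of type $G^\pm$ or $H^\pm$ from $(s,x)$ succeeds if $u^{s,x}$ realizes the translate of the corresponding event. It then ends at the earliest seed that realizes the event, taking the leftmost one in case of a tie. Given $\calf_s$, a move fails with probability less than $\delta$. This remains true if $s$ is a grid-valued stopping time and $x$ is $\calf_s$-measurable. The end of a successful move is again such a random point. Since $L \leq 2\ell$, a move uses only the noise within distance $2\ell$ of $x$.

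\emph{Step 2: Journeys.} A \emph{step} to the right is a move $G^+$ followed by a move $H^+$. If it succeeds, its displacement lies in $[\ell,2\ell]$ and its duration in $[T,4T]$. Steps to the left are defined symmetrically. To \emph{steer} towards $z$ means to step to the right from positions $x \leq z$, and to the left otherwise. If the distance to $z$ exceeds $2\ell$, it then decreases by at least $\ell$. If it is at most $2\ell$, it remains so.

To the site $(j,k)$ we attach the time-space box
\begin{align*}
B(j,k) := [20Tk, 20Tk + 4T) \times [4\ell j - 2\ell, 4\ell j + 2\ell].
\end{align*}
A \emph{journey} from a point of $B(j,k)$ to the site $(j \pm 1,k+1)$ steers towards $4\ell(j \pm 1)$. It succeeds as soon as a step ends at a time at least $20T(k+1)$, and it fails if a move fails before that. A journey contains at most $20$ steps, and a successful one contains at least $5$. The initial distance to the target is at most $6\ell$. So a successful journey ends in $B(j \pm 1,k+1)$. A journey uses only the noise within distance $8\ell$ of $4\ell j$.

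\emph{Step 3: Comparison with percolation.} The site $(0,0)$ is \emph{reached}, at the point $(0,0)$. Each reached site launches its two journeys from its point. Any other site is reached if some journey to it succeeds. Its point is then the end of the journey that arrives first, with preference for the left one in case of a tie. A site is \emph{bad} if it is reached and one of its two journeys fails.

Launch times are stopping times, and two journeys contain at most $80$ moves. Thus $(j,k)$ is bad with conditional probability at most $80\delta$, given $\calf_{20Tk}$. This event belongs to $\calf_{20T(k+2)}$. The journeys leading to $(j,k)$ are launched before time $20Tk$. So, given $\calf_{20Tk}$, the event depends only on the later increments of the noise within distance $12\ell$ of $4\ell j$. For sites on level $k$ at mutual distance greater than $6$, these events are therefore conditionally independent.

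Among $N$ sites as in Lemma \ref{lemma-OP}, at least $N/2$ have levels of the same parity. Conditioning successively on these levels, we see that all $N$ sites are bad with probability at most $(80\delta)^{N/2} \leq a^N$. Every site on a path from $(0,0)$ without bad sites is reached. So with probability at least $1-\eps$, every level contains a reached site.

\emph{Step 4: Passage to the limit.} Fix $k \geq 1$ and a bounded domain $D$ containing all intervals that can be used up to level $k$. Let $u^n$ solve (\ref{approx}) on $D$, starting from $\varphi$. By Lemma \ref{lemma-comp} and the Markov property, the following holds almost surely for all of the countably many relevant $(s,x)$: if $u_s^n \geq \varphi(\cdot - x)$, then $u^n \geq u^{s,x}$ from time $s$ on. By induction, $u^n$ has a seed at the end of each successful move of the construction up to level $k$. Hence the closed event
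\begin{align*}
\big\{ \max \{ \| u_t \|_\infty : 20Tk \leq t \leq 20Tk + 4T \} \geq K \big\}
\end{align*}
has probability at least $1-\eps$ for all large $n$. The same is then true under $\bbp_\varphi^{D,g}$, and by Proposition \ref{prop-mono} under $\bbp_\varphi^{\R,g}$. Since $0$ is absorbing, we conclude by letting $k \to \infty$.
\end{proof}

\section{Continuity of the survival probability}\label{sec-main}

The two directions of Section \ref{sec-FV} combine to give our main results.

\begin{theorem}\label{thm-main}
Assume that:
\begin{enumerate}
\item The growth rate $g$ is confining.
\item The growth rates $g_k$, $k \in \N$, are admissible.
\item We have $g_k \to g$ locally uniformly on $\R_+$.
\end{enumerate}
Then $\rho(g_k,\psi) \to \rho(g,\psi)$ for every $\psi \in \calc_\R$.
\end{theorem}

\begin{proof}
Since $\rho(g,\psi) = \inf_t \bbp_\psi^g(u_t \neq 0)$, Corollary \ref{cor-TV} gives $\limsup_k \rho(g_k,\psi) \leq \rho(g,\psi)$.

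For the lower bound we may assume $\rho(g,\psi) > 0$. Let $\eps \in (0,\rho(g,\psi))$, and take $\delta$ from Proposition \ref{prop-suff}. Under $\bbp_\psi^g$ we have $q(u_t) \to 0$ along the integers on the event of survival. Hence $q$ takes arbitrarily small values on $\calc_\R$. By monotonicity there is an even $\varphi \in \calc_\R$ with $q(\varphi) < \delta^4/2$. By Proposition \ref{prop-nec}, the pair $(g,\varphi)$ satisfies ${\rm FV}(\delta)$. By Corollary \ref{cor-TV}, so does $(g_k,\varphi)$ for large $k$. Thus $\rho(g_k,\varphi) \geq 1-\eps$ for large $k$.

By Corollary \ref{cor-seed}(2) and continuity of the paths, there is a finite set of rational times such that the event $O$ of a seed at one of these times satisfies $\bbp_\psi^g(O) \geq \rho(g,\psi) - \eps$. Apply the Markov property at the first such time, together with monotonicity and translation invariance. This gives $\rho(g_k,\psi) \geq \bbp_\psi^{g_k}(O) \, \rho(g_k,\varphi)$. By Corollary \ref{cor-TV},
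\begin{align*}
\liminf_{k \to \infty} \rho(g_k,\psi) \geq (\rho(g,\psi) - \eps)(1-\eps).
\end{align*}
Now let $\eps \to 0$.
\end{proof}

\begin{theorem}\label{thm-critical}
Let $g$ be confining. There is $\theta_c(g) \in \R$ such that, for every $\psi \in \calc_\R \setminus \{ 0 \}$,
\begin{align*}
\rho(\theta + g,\psi) > 0 \quad \Longleftrightarrow \quad \theta > \theta_c(g).
\end{align*}
Moreover, $\theta \mapsto \rho(\theta + g,\psi)$ is continuous on $\R$. In particular, at $\theta = \theta_c(g)$ the solution dies out in finite time almost surely.
\end{theorem}

\begin{proof}
Each $\theta + g$ is confining, so continuity follows from Theorem \ref{thm-main}. By Lemma \ref{lemma-linear} and Proposition \ref{prop-mono}, a solution starting from $\psi \neq 0$ dominates any given element of $\calc_\R$ at time one with positive probability. Hence the set $\Theta := \{ \theta : \rho(\theta + g,\psi) > 0 \}$ does not depend on $\psi \neq 0$. It is open by continuity, and by monotonicity it contains $[\theta,\infty)$ whenever it contains $\theta$.

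For $\theta < -\kappa$ we have $\E X_t \leq e^{(\theta+\kappa)t} X_0 \to 0$, so $\theta \notin \Theta$ by Lemma \ref{lemma-die}. It remains to show that $\Theta \neq \emptyset$. By (\ref{MT}) there is a logistic rate $g_*$ with $\rho(g_*,\psi) > 0$. The rates $g_k := g_* \wedge (k + g)$ are admissible and converge to $g_*$ locally uniformly. By Theorem \ref{thm-main}, $\rho(k+g,\psi) \geq \rho(g_k,\psi) > 0$ for large $k$.
\end{proof}

\section{Applications}\label{sec-app}

We turn to the two equations from the introduction. The first is the KPP equation
\begin{align}\label{KPP}
\partial_t u = \partial_{xx} u + \theta u - u^2 + \sqrt{u} \, \dot W, \quad \theta > 0,
\end{align}
whose survival probability we denote by $\rho(\theta,\psi)$. We recall three known facts; see \cite[Thm. 2.2]{Tribe}, \cite{HT} and the summary in \cite[Sec. 1]{Kliem2}.
\begin{itemize}
\item Equation (\ref{KPP}) is well posed in law in the space $C_{\rm tem}^+$ of nonnegative continuous functions of subexponential growth.
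\item It is self-dual:
\begin{align}\label{duality}
\E_\psi \, e^{-2 \la u_t,\chi \ra} = \E_\chi \, e^{-2 \la \psi,u_t \ra} \quad \text{for $\psi,\chi \in C_{\rm tem}^+$.}
\end{align}
\item Its upper stationary law $\mu_\theta$ satisfies
\begin{align}\label{upper}
\int e^{-2 \la w,\chi \ra} \mu_\theta(dw) = 1 - \rho(\theta,\chi) \quad \text{for $\chi \in \calc_\R$.}
\end{align}
\end{itemize}

Fix $\chi \in \calc_\R$ with $\la \chi,1 \ra = 1$, and let $v$ solve (\ref{KPP}) starting from $\chi$. Write $v_s^z := v_s(\cdot + z)$ and $S_\delta := S_\delta^\R$. For $\delta \geq 0$ and $w \in \calc_\R$ define
\begin{align*}
\Sigma_T := \int_0^T \E \la v_s,1 \ra ds, \qquad \Phi_s^\delta(w) := \int_\R \E \big[ 1 - e^{-2 \la S_\delta w,v_s^z \ra} \big] dz.
\end{align*}
From $y - y^2/2 \leq 1 - e^{-y} \leq y$ and Young's convolution inequality we get, with $m = \la w,1 \ra$,
\begin{align}\label{Phi-bounds}
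2m \, \E \la v_s,1 \ra - 2m^2 \, \E \| v_s \|_2^2 \leq \Phi_s^\delta(w) \leq 2m \, \E \la v_s,1 \ra.
\end{align}
The next lemma adapts an idea of Swart \cite{Swart} for the contact process. One builds an almost harmonic function from the dual process and then exponentiates it.

\begin{lemma}\label{lemma-div}
If $\Sigma_\infty = \infty$, then for all $\eps > 0$ and all $\psi \in \calc_\R$ with mass $m$,
\begin{align*}
\rho(\theta + \eps,\psi) \geq 1 - \exp \big( -2\eps m (1 - \theta m) \big).
\end{align*}
\end{lemma}

\begin{proof}
Fix $\delta,T > 0$ and put $\Psi := \Sigma_T^{-1} \int_0^T \Phi_s^\delta ds$. Taking expectations in (\ref{def-Y}) gives $\int_0^T \E \| v_s \|_2^2 ds \leq 1 + \theta \Sigma_T$. So (\ref{Phi-bounds}) yields
\begin{align}\label{Psi-lower}
\Psi(\psi) \geq 2m - 2m^2 (\theta + 1/\Sigma_T).
\end{align}
Let $u$ solve (\ref{KPP}) with parameter $\theta + \eps$, starting from $\psi$. For $a,b \in \calc_\R$ set $F(a,b) := e^{-2 \la S_\delta a,b \ra} = F(b,a)$ and
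\begin{align*}
\Gamma(a,b) := 2F(a,b) \big( \la a,(S_\delta b)'' + \theta S_\delta b \ra - \la a^2,S_\delta b \ra - \la a,(S_\delta b)^2 \ra \big).
\end{align*}
By It\^o's formula, $1 - F(a,v_s^z)$ has drift $\Gamma(v_s^z,a)$. Likewise, $1 - F(u_t,b)$ has drift $\Gamma(u_t,b) + 2\eps F(u_t,b) \la u_t,S_\delta b \ra$ and martingale part $\int 2F(u_t,b) \, dM_t(S_\delta b)$. By Jensen's inequality, $S_\delta(b^2) \geq (S_\delta b)^2$, and similarly for $a$. Therefore
\begin{align*}
\Gamma(a,b) - \Gamma(b,a) &= 2F(a,b) \big( \la a,S_\delta(b^2) - (S_\delta b)^2 \ra - \la b,S_\delta(a^2) - (S_\delta a)^2 \ra \big)
\\ &\geq -2 \la b,S_\delta(a^2) - (S_\delta a)^2 \ra.
\end{align*}
Now put $b = v_s^z$, integrate over $z$, $s$ and the law of $v$, and divide by $\Sigma_T$. The moment bounds (\ref{moments}) justify the use of Fubini's theorem. We find that $\Psi(u_t)$ has martingale part $\int\!\!\int k_t \, dM$, where
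\begin{align*}
k_t(x) := \frac{2}{\Sigma_T} \int_0^T \!\! \int_\R \E \big[ F(a,v_s^z) \, S_\delta v_s^z(x) \big] \Big|_{a = u_t} dz \, ds \in [0,2].
\end{align*}
Its drift is at least
\begin{align*}
\frac{\Phi_T^\delta(u_t) - \Phi_0^\delta(u_t)}{\Sigma_T} + \eps \la u_t,k_t \ra - 2 \big( \| u_t \|_2^2 - \| S_\delta u_t \|_2^2 \big) \geq \eps \la u_t,k_t \ra - r_t,
\end{align*}
where $r_t := 2X_t/\Sigma_T + 2 ( \| u_t \|_2^2 - \| S_\delta u_t \|_2^2 ) \geq 0$. Since $k_t^2 \leq 2k_t$, the drift of $e^{-\eps \Psi(u_t)}$ is at most $\eps r_t$. As $\Psi(0) = 0$, we obtain
\begin{align*}
\bbp(u_t = 0) \leq \E \, e^{-\eps \Psi(u_t)} \leq e^{-\eps \Psi(\psi)} + \eps \int_0^t \E \, r_s \, ds.
\end{align*}
Insert (\ref{Psi-lower}). Then let $\delta \to 0$, $T \to \infty$ and $t \to \infty$, in this order.
\end{proof}

\begin{lemma}\label{lemma-conv}
If $\Sigma_\infty < \infty$, then there are $c,C > 0$ such that
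\begin{align}\label{exp-decay}
\E_\psi X_t + \bbp_\psi(u_t \neq 0) \leq C \la \psi,1 \ra e^{-ct} \quad \text{for all $t \geq 1$ and $\psi \in \calc_\R$.}
\end{align}
\end{lemma}

\begin{proof}
Jensen's inequality gives $\Phi_0^0(w) \geq \int (1 - e^{-2w}) dx \geq \frac12 \la w \wedge 1,1 \ra$. By (\ref{duality}) we have $\E_\psi \Phi_0^0(u_s) = \Phi_s^0(\psi)$. Together with (\ref{mass-bound}) and (\ref{Phi-bounds}), this yields
\begin{align*}
\E_\psi X_T \leq 4 C_0 (\Sigma_T - \Sigma_{T-1}) \la \psi,1 \ra.
\end{align*}
For large $T$ the right-hand side is at most $\frac12 \la \psi,1 \ra$, for all $\psi$. The Markov property and the bound $\E_\psi X_t \leq e^{\theta t} \la \psi,1 \ra$ now give exponential decay of the mean. By Lemma \ref{lemma-die}, $\bbp_\psi(u_t \neq 0) \leq C \, \E_\psi X_{t-1}$.
\end{proof}

\begin{theorem}\label{thm-KPP}
Equation (\ref{KPP}) has the following properties.
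\begin{enumerate}
\item For every $\theta < \theta_c$ the exponential bound (\ref{exp-decay}) holds.
\item For $\theta = \theta_c$, every solution starting in $\calc_\R$ dies out almost surely. Every solution starting in $C_{\rm tem}^+$ satisfies $\la u_t,\varphi \ra \to 0$ in probability for all $\varphi \in \calc_\R$. In particular, $\delta_0$ is the only stationary law on $C_{\rm tem}^+$.
\item For $\theta > \theta_c$ and $\psi \in \calc_\R$ with $\la \psi,1 \ra \geq 1/(2\theta_c)$,
\begin{align*}
\rho(\theta,\psi) \geq 1 - \exp \bigg( -\frac{\theta - \theta_c}{2\theta_c} \bigg).
\end{align*}
\item Regarded as a law on Radon measures with the vague topology, $\mu_\theta$ is weakly continuous in $\theta$. In particular, $\mu_\theta \to \delta_0$ as $\theta \downarrow \theta_c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\theta < \theta_c$. If $\Sigma_\infty$ were infinite, Lemma \ref{lemma-div} with small $m$ and $\eps$ would give survival below $\theta_c$. So Lemma \ref{lemma-conv} applies, which proves (1). Statement (2) follows from Theorem \ref{thm-critical} and (\ref{duality}).

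For (3), let $\theta' \in (\theta_c,\theta)$. At the parameter $\theta'$ we have $\Sigma_\infty = \infty$, by Lemma \ref{lemma-conv}. By monotonicity we may assume that $\la \psi,1 \ra = 1/(2\theta_c)$. Apply Lemma \ref{lemma-div} at $\theta'$ with $\eps = \theta - \theta'$, and let $\theta' \downarrow \theta_c$.

Finally, by (\ref{upper}) and Theorem \ref{thm-critical}, the Laplace functional of $\mu_\theta$ is continuous in $\theta$ and equals one at $\theta_c$. This proves (4).
\end{proof}

The second equation models a population with an Allee effect \cite{Villa}:
\begin{align}\label{Allee}
\partial_t u = \partial_{xx} u + \theta u + b u^2 - c u^3 + \sqrt{u} \, \dot W, \quad \theta,b \in \R, \ c > 0.
\end{align}
For $b > 0$, the largest nonnegative zero of the reaction term jumps from $0$ to $b/(2c)$ at $\theta = -b^2/(4c)$. The survival probability has no jump, however large $b$ is.

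\begin{proposition}
For every $\psi \in \calc_\R$, the survival probability of (\ref{Allee}) is jointly continuous in $(\theta,b,c)$. For all $b$ and $c$, the critical value of $\theta$ is finite, and at this value the solution dies out almost surely.
\end{proposition}

\begin{proof}
The growth rate is confining, so Theorems \ref{thm-main} and \ref{thm-critical} apply.
\end{proof}

\begin{remark}
The statements about stationary laws in Theorem \ref{thm-KPP} rely on self-duality. For (\ref{Allee}) we have not shown that a nontrivial stationary law forces survival from compactly supported data. So we make no claim about the continuity of the stationary density, which is the order parameter in \cite{Hinrichsen,Villa}.
\end{remark}

\appendix

\section{Moments and convergence of the approximations}\label{app}

Here we supply the estimates for the regularized equations. The method is standard; see \cite{Shiga,Walsh}. Put $p_t^D := 0$ for $t \leq 0$. We use the bound $p_t^D \leq (4\pi t)^{-1/2}$ and the classical estimate
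\begin{align}\label{kernel}
\int_0^T \!\! \int \big| p_{t-\tau}^D(x,z) - p_{s-\tau}^D(y,z) \big|^2 dz \, d\tau \leq C \big( |t-s|^{1/2} + |x-y| \big), \quad s,t \leq T.
\end{align}

\begin{lemma}\label{lemma-app}
Let $g$ be admissible. Let $w^n$ be the solution of (\ref{approx}) on a domain $D$, or the solution of (\ref{approx-v}), in which case $D := \R$ below. For $k \geq 1$ and $T > 0$,
\begin{align}\label{moments}
\E \big[ w_t^n(x)^k \big] \leq C S_t^D \psi(x), \quad t \leq T, \ x \in \R,
\end{align}
where $C$ depends only on $\kappa$, $k$, $T$ and an upper bound for $\psi$. The laws of $w^n$ are tight on $\Omega$. Every limit point is a solution on $D$ and satisfies (\ref{moments}).
\end{lemma}

\begin{proof}
The coefficients are Lipschitz. So Picard iteration gives a random field version of $w^n$ whose moments are bounded on $[0,T] \times \R$ for fixed $n$. It is nonnegative by the applications of Theorem \ref{thm-Tappe} in Section \ref{sec-cones}, which do not use the present lemma.

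Let $\pi_n$ be the orthogonal projection onto the span of the functions $e_j$ in use. The martingale part of $\la w^n,\chi \ra$ has bracket density
\begin{align}\label{bracket}
\| \pi_n(\sigma_n(u^n)\chi) \|_2^2 \quad \text{or} \quad \| \pi_n(\sigma_n(u^n)\chi) \|_2^2 + \| \pi_n(\sigma_n(v^n-u^n)\chi) \|_2^2,
\end{align}
respectively. In both cases this is at most $\la w^n,\chi^2 \ra$. Since $f_n(w) \leq \kappa w$, variation of constants gives
\begin{align*}
0 \leq w_t^n(x) \leq e^{\kappa t} S_t^D \psi(x) + I_t(x),
\end{align*}
where $I_t(x)$ is a stochastic integral with bracket at most $e^{2\kappa t} \int_0^t \la p_{t-s}^D(x,\cdot)^2,w_s^n \ra ds$. This proves (\ref{moments}) for $k=1$. If (\ref{moments}) holds for $k$, then the inequalities of Burkholder--Davis--Gundy and Jensen give
\begin{align*}
\E \big[ w_t^n(x)^{2k} \big] &\leq C S_t^D \psi(x) + C \int_0^t \!\! \int p_{t-s}^D(x,y)^2 \, \E \big[ w_s^n(y)^k \big] dy \, ds
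\\ &\leq C S_t^D \psi(x) \bigg( 1 + \int_0^t \frac{ds}{\sqrt{t-s}} \bigg).
\end{align*}
So (\ref{moments}) holds for all powers of two, and hence for all $k \geq 1$.

As $\psi$ has compact support, $S_t^D \psi(x) \leq C e^{-|x|}$ for $t \leq T$. Put $\bar w_t := w_t^n - S_t^D \psi$. By (\ref{kernel}) and (\ref{moments}), the $2k$-th moment of $\bar w_t(x) - \bar w_s(y)$ is at most $C (|t-s|^{1/2} + |x-y|)^k$. For $|x-y| \leq 1$ it is also at most $C e^{-|x|}$. We take the geometric mean of these two bounds and apply Kolmogorov's criterion with $k$ large. It follows that some H\"older norm of $\bar w$ on $[0,T] \times [i,i+1]$ has expectation at most $C e^{-c|i|}$, uniformly in $n$ and $i \in \Z$. This gives tightness in $\Omega$.

Finally, suppose that $a_n \to a$ in $\cale$ with $a_n \geq 0$. Then $f_n(a_n) \to f(a)$ in $L^1$. Also $\sigma_n(a_n) \to \sqrt a$ in $L^2$, because $|\sigma_n(a_n) - \sigma_n(a)|^2 \leq |a_n - a|$ and $\sigma_n(a) \uparrow \sqrt a$. The projections $\pi_n$ converge strongly to the identity on $L^2(D)$. So along any subsequence that converges jointly in law, the drift converges to the drift in (\ref{MP}), and (\ref{bracket}) converges to $\la w,\chi^2 \ra$. The bounds (\ref{moments}) give uniform integrability, so the martingale problem passes to the limit. The bounds themselves pass to the limit by Fatou's lemma.
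\end{proof}

\begin{thebibliography}{99}

\bibitem{BGray} Bezuidenhout, C., Gray, L. (1994): Critical attractive spin systems. \emph{Ann. Probab.} {\bf 22}, 1160--1194.

\bibitem{BG} Bezuidenhout, C., Grimmett, G. (1990): The critical contact process dies out. \emph{Ann. Probab.} {\bf 18}, 1462--1482.

\bibitem{CKNP} Chen, L., Khoshnevisan, D., Nualart, D., Pu, F. (2023): Central limit theorems for spatial averages of the stochastic heat equation via Malliavin--Stein's method. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} {\bf 11}.

\bibitem{Durrett} Durrett, R. (1995): Ten lectures on particle systems. Lecture Notes in Math. {\bf 1608}, Springer, 97--201.

\bibitem{Hinrichsen} Hinrichsen, H. (2000): First-order transitions in fluctuating 1+1-dimensional nonequilibrium systems. Preprint.

\bibitem{HT} Horridge, P., Tribe, R. (2004): On stationary distributions for the KPP equation with branching noise. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 40}, 759--770.

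\bibitem{Kliem1} Kliem, S.: Travelling wave solutions to the KPP equation with branching noise arising from initial conditions with compact support. arXiv:1508.00687.

\bibitem{Kliem2} Kliem, S.: Right marker speeds of solutions to the KPP equation with noise. arXiv:1806.05915.

\bibitem{LiSun} Li, P.-S., Sun, Z. (2026): Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion. arXiv:2612.17220.

\bibitem{Liggett} Liggett, T.~M. (1999): \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes.} Springer.

\bibitem{Milian} Milian, A. (2002): Comparison theorems for stochastic evolution equations. \emph{Stochastics Stochastics Rep.} {\bf 72}, 79--108.

\bibitem{MT94} Mueller, C., Tribe, R. (1994): A phase transition for a stochastic PDE related to the contact process. \emph{Probab. Theory Related Fields} {\bf 100}, 131--156.

\bibitem{MT95} Mueller, C., Tribe, R. (1995): Stochastic p.d.e.'s arising from the long range contact and long range voter processes. \emph{Probab. Theory Related Fields} {\bf 102}, 519--545.

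\bibitem{MT11} Mueller, C., Tribe, R. (2011): A phase diagram for a stochastic reaction diffusion system. \emph{Probab. Theory Related Fields} {\bf 149}, 561--637. arXiv:0901.3859.

\bibitem{Perkins} Perkins, E. (2002): Dawson--Watanabe superprocesses and measure-valued diffusions. Lecture Notes in Math. {\bf 1781}, Springer.

\bibitem{Shiga} Shiga, T. (1994): Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \emph{Canad. J. Math.} {\bf 46}, 415--437.

\bibitem{Swart} Swart, J.~M. (2018): A simple proof of exponential decay of subcritical contact processes. \emph{Probab. Theory Related Fields} {\bf 170}, 1--9.

\bibitem{Tappe} Tappe, S. (2024): Invariant cones for jump-diffusions in infinite dimensions. \emph{Nonlinear Differential Equations Appl.} {\bf 31}, Article 107. Numbering refers to the arXiv version of November 2023.

\bibitem{Tribe} Tribe, R. (1996): A travelling wave solution to the Kolmogorov equation with noise. \emph{Stochastics Stochastics Rep.} {\bf 56}, 317--340.

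\bibitem{Villa} Villa Mart\'in, P., Bonachela, J.~A., Levin, S.~A., Mu\~noz, M.~A. (2015): Eluding catastrophic shifts. \emph{Proc. Natl. Acad. Sci. USA} {\bf 112}, E1828--E1836.

\bibitem{Walsh} Walsh, J.~B. (1986): An introduction to stochastic partial differential equations. Lecture Notes in Math. {\bf 1180}, Springer, 265--439.

\end{thebibliography}

\end{document}
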